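\documentclass[10pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem*{tthm}{\large Theorem}
\newtheorem*{tquestion}{Question}
\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}

\newcommand{\oone}{{\omega_1}}
\newcommand{\N}{\mathbb N}
\newcommand{\pid}{\mathrm{PID}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\rs}{{\restriction}}
\newcommand{\dn}{^{\downarrow}}
\newcommand{\Om}{\varOmega}
\newcommand{\La}{\varLambda}
\newcommand{\bS}{\mathbb S}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathcal R}
\newcommand{\I}{\mathcal I}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\ce}{\mathsf e}
\newcommand{\cS}{\mathsf S}
\newcommand{\cC}{\mathsf C}

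\begin{document}

\title{On the $P$-ideal dichotomy and the size of the continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $P$-ideal dichotomy implies that every $(\oone,\oone)$ gap in
$\mathcal P(\N)/\Fin$ is equivalent to one satisfying Hausdorff's condition. It is
destroyed by adding a Cohen real or uncountably many random reals, and
Todor\v cevi\'c has asked whether it implies $2^{\aleph_0}\le\aleph_2$. We show that
it does not. Starting from a supercompact cardinal, we construct models of the full
dichotomy in which the continuum is arbitrarily large.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{$P$-ideal} on a set $X$ is an ideal $\I$ of countable subsets of $X$,
containing the finite sets, in which every countable subfamily has an upper bound
under almost inclusion $\subseteq^*$. A set $Z\subseteq X$ is \emph{orthogonal} to
$\I$ if it has finite intersection with every member of $\I$. The \emph{$P$-ideal
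dichotomy} ($\pid$) says that for every $P$-ideal $\I$ on any set $X$, either
\begin{enumerate}[(i)]
\item some uncountable subset of $X$ has all of its countable subsets in $\I$, or
\item $X$ is a countable union of sets orthogonal to $\I$.
\end{enumerate}
The case $X=\oone$ is the principle $(*)$ of Abraham and
Todor\v cevi\'c~\cite{AT}. The general statement is due to
Todor\v cevi\'c~\cite{T00}. It follows from the Proper Forcing Axiom, and it is
consistent with the Continuum Hypothesis relative to a supercompact cardinal.

A basic example of alternative (i) comes from gaps. Two strictly
$\subseteq^*$-increasing sequences $(a_\alpha:\alpha<\theta)$ and
$(b_\beta:\beta<\mu)$ of subsets of $\N$ form a \emph{$(\theta,\mu)$ gap} if each
$a_\alpha\cap b_\beta$ is finite, but no set almost includes every $a_\alpha$ and is
almost disjoint from every $b_\beta$. Hausdorff~\cite{Ha} obtained an
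$(\oone,\oone)$ gap by arranging that
\begin{equation}\label{eq:H}
 \{\alpha<\beta:a_\alpha\cap b_\beta\subseteq k\}\text{ is finite}
 \quad\text{for all $\beta<\oone$ and $k\in\N$.}
\end{equation}
Under $(*)$ every $(\oone,\oone)$ gap has a cofinal subgap with this property, and
there are no Souslin trees~\cite{AT}. The full dichotomy also affects larger
cardinals. It refutes Jensen's square principles~\cite{T00}, and so has large
cardinal strength. It implies the Singular Cardinals Hypothesis~\cite{V}, and it
implies that the bounding number $\mathfrak b$ is at most $\aleph_2$
(see~\cite{T11}).

The standard models of $\pid$ come from countable support iterations and satisfy
$2^{\aleph_0}\le\aleph_2$. One cannot enlarge their continuum with Cohen reals, since
a Cohen real adds a Souslin tree~\cite{Sh84}. Random reals looked more promising, as
Hirschorn~\cite{H07} proved that they add no Souslin tree to a model of $(*)$.
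However, in~\cite{H08} he used uncountably many random reals to build an
indestructible gap that is not equivalent to any gap satisfying~\eqref{eq:H}. Hence
$(*)$ fails in those extensions too. Various other consequences of the Proper Forcing
Axiom are compatible with a large continuum (see~\cite{AM}), but to our knowledge the
following problem (see~\cite{T11}) has remained open.

\begin{tquestion}[Todor\v cevi\'c]
Does $\pid$ imply that $2^{\aleph_0}\le\aleph_2$\textup?
\end{tquestion}

We show that the dichotomy puts no bound on the continuum.

\begin{tthm}
Let $\kappa$ be supercompact, and let $\lambda\ge\kappa$ be a cardinal with
$\lambda^{<\kappa}=\lambda$. Then there is a poset, preserving $\oone$ and all
cardinals $\ge\kappa$, which forces
\[
 \pid,\qquad \kappa=\aleph_2\qquad\text{and}\qquad 2^{\aleph_0}=\lambda .
\]
It also forces that there is a nonmeager set of reals of size $\aleph_1$.
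\end{tthm}

For example, $\lambda=\kappa^+$ gives $2^{\aleph_0}=\aleph_3$. For gaps the Theorem
has the following consequence.

\begin{cor}
Relative to a supercompact cardinal, the following is consistent with an arbitrarily
large continuum. Every $(\theta,\mu)$ gap with $\theta$ and $\mu$ regular and
uncountable has $\theta=\mu=\oone$, and has a cofinal subgap satisfying Hausdorff's
condition.
\end{cor}
\begin{proof}
We recall why this follows from $\pid$ (cf.~\cite{AT,T00}). Assume $\theta\ge\mu$.
Let $f_\beta(\alpha)$ be the least $k$ with $a_\alpha\cap b_\beta\subseteq k$, and let
$\I$ consist of the countable subsets of $\theta$ on which some $f_\beta$ is
finite-to-one. A witness $\beta$ can always be increased, so $\I$ is a $P$-ideal.
Every $f_\beta$ is bounded on an orthogonal set $Z$. Thus $Z$ cannot be cofinal, or
else $\bigcup_{\alpha\in Z}a_\alpha$ would fill the gap. Hence (i) holds, say for the
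increasing sequence $(\alpha_\xi:\xi<\oone)$.

If this sequence were bounded by some $\alpha<\theta$, there would be a $k$ with
$a_{\alpha_\xi}\setminus k\subseteq a_\alpha$ for infinitely many $\xi$, and every
$f_\beta$ would be bounded on those $\alpha_\xi$. So it is cofinal, and
$\theta=\mu=\oone$. Choose increasing $\beta_\xi$ witnessing
$\{\alpha_\eta:\eta<\xi\}\in\I$. Then $(a_{\alpha_\xi},b_{\beta_\xi}:\xi<\oone)$
satisfies~\eqref{eq:H}.
\end{proof}

Our poset is a $\sigma$-closed forcing followed by a ccc forcing. Both are indexed by
a well-founded partial order in which each index has fewer than $\kappa$
predecessors. An index forces alternative (i) for an ideal that it finds in the model
generated by its predecessors, regardless of what is done elsewhere. The difficulty is
to keep incomparable indices from spoiling each other's chain condition. For this we
attach a generic club to each finite antichain of indices, and use it to keep their
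points apart.

Several ingredients are borrowed. The clubs are Jensen's fast clubs (see~\cite{DJ}).
Separating points by such a club in order to obtain the ccc is the method
of~\cite{AS} and~\cite{ARS}. Baumgartner~\cite{B} added many almost disjoint subsets
of $\oone$ with countable conditions and then thinned them with finite ones. Finite
support iterations with partial memory appear in~\cite{Sh00}, and the preservation
argument in Lemma~\ref{l:category} follows~\cite{JS}.

\begin{remark}
In our models $\mathfrak b=\aleph_1$. We do not decide whether $\pid$ together with
$\mathfrak b=\aleph_2$, or with $\mathrm{MA}_{\aleph_1}$, bounds the continuum.
\end{remark}

\section{Construction}

\subsection{Combinatorial characterization}

Let $\I$ be a $P$-ideal on $X$. A family $\F$ of nonempty finite subsets of $X$ is
\emph{$\I$-large} if some $b\in\I$ includes infinitely many pairwise disjoint members
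of $\F$. Equivalently, there is a $b\in\I$ such that $b\setminus E$ includes a member
of $\F$ for every finite $E$.

A \emph{tower} is a sequence $\vec a=(a_\xi:\xi<\oone)$ with $a_\xi\subseteq\xi$, and
$a_\xi\subseteq^*a_\eta$ for $\xi<\eta$. Together with the finite sets it generates a
$P$-ideal on $\oone$. The tower is \emph{hitting} if no uncountable set is orthogonal
to this ideal. For $S\subseteq\oone$, let $\Q(\vec a,S)$ be the poset of pairs
$(F,P)$ of finite sets $F\subseteq S$ and $P\subseteq\oone$, where
$(F',P')\le(F,P)$ if $F'\supseteq F$, $P'\supseteq P$ and
\begin{equation}
 (F'\setminus F)\cap\xi\subseteq a_\xi\quad\text{for all $\xi\in P$.}
\end{equation}
Two conditions are compatible iff their coordinatewise union extends both. If $S$ is
unbounded, then the first coordinates of a generic filter have as their union an
unbounded $A\subseteq S$ such that
\begin{equation}\label{eq:A}
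 A\cap\xi\subseteq^*a_\xi\quad\text{for all $\xi<\oone$.}
\end{equation}

Given finitely many towers $\vec a^\iota$ $(\iota\in K)$, put
$a^K_\xi=\{(\iota,x):\iota\in K,\ x\in a^\iota_\xi\}$, and let $\I_K$ be the
$P$-ideal on $K\times\oone$ generated by these sets and the finite sets. For a finite
set $F$ of pairs $(\iota,x)$, the expressions $\min F$ and $\max F$ refer to the
ordinals $x$. A family of nonempty finite sets is \emph{unbounded} if their minima are
unbounded in $\oone$.

\begin{lem}\label{l:ccc}
A finite product $\prod_{\iota\in K}\Q(\vec a^\iota,S_\iota)$ has the ccc iff every
unbounded family of nonempty finite subsets of
$Y=\{(\iota,x):\iota\in K,\ x\in S_\iota\}$ is $\I_K$-large.
\end{lem}
\begin{proof}
View conditions as pairs of finite sets $F\subseteq Y$ and $P\subseteq K\times\oone$.

Suppose $\F$ is unbounded and not large. Pick $F_\alpha\in\F$ $(\alpha<\oone)$ with
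$\max F_\alpha<\xi_\beta=\min F_\beta$ for $\alpha<\beta$, and let
$p_\alpha=(F_\alpha,K\times\{\xi_\alpha\})$. If $\alpha<\beta$ and $p_\alpha$ is
compatible with $p_\beta$, then $F_\alpha\subseteq a^K_{\xi_\beta}$. For each $\beta$
this happens for only finitely many $\alpha$, so the free set lemma gives an
uncountable antichain.

For the converse, refine a given uncountable set of conditions to
$p_\alpha=(F\cup F_\alpha,P\cup P_\alpha)$ $(\alpha<\oone)$, where for $\alpha<\beta$
the ordinals of $F\cup P$ lie below those of $F_\alpha\cup P_\alpha$, which lie below
those of $F_\beta\cup P_\beta$. Any two conditions with $F_\alpha$ empty are
compatible, so assume that no $F_\alpha$ is empty. By largeness there are $\xi$ and a
countably infinite $\varGamma\subseteq\oone$ with $F_\alpha\subseteq a^K_\xi$ for all
$\alpha\in\varGamma$. Take $\beta$ above $\varGamma$ with $F_\beta\cup P_\beta$ above
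$\xi$. For all but finitely many $\alpha\in\varGamma$ we have
$F_\alpha\subseteq a^K_\eta$ for every $\eta$ occurring in $P_\beta$, and then
$p_\alpha$ and $p_\beta$ are compatible.
\end{proof}

\begin{lem}\label{l:category}
After a finite support iteration of ccc posets of the form $\Q(\vec a,S)$, the ground
model elements of $\N^\N$ form a nonmeager set.
\end{lem}
\begin{proof}
Call a ccc poset \emph{good} if, for every name $\dot U$ for a dense open subset of
$\N^\N$, comeagerly many $x$ of the ground model are forced to lie in $\dot U$. It
suffices to prove that the iteration is good.

Suppose first that $\Q(\vec a,S)$ has the ccc, and let $\dot U$ be given. For each
basic open set $O$, fix a maximal antichain of conditions each forcing some specific
basic open subset of $O$ into $\dot U$. The union $\mathcal A$ of these antichains is
countable, so its ordinals lie below some $\delta<\oone$. For $q=(F,P)$ with
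$\delta\in P$, let $U_q$ be the union of the basic open sets forced into $\dot U$ by
some member of $\mathcal A$ compatible with $q$. This is a dense open set. It depends
only on $F\cap\delta$, $P\cap\delta$ and $\bigcap_{\xi\in P\setminus\delta}a_\xi$,
and the last of these is a cofinite subset of $a_\delta$. Hence there are only
countably many sets $U_q$. Any $x$ lying in all of them is forced into $\dot U$,
because the conditions with $\delta\in P$ are dense.

Goodness passes to two step iterations, by applying it first to the second poset and
then to the names for the resulting countably many dense open sets. At limits of
uncountable cofinality, $\dot U$ appears at an earlier stage. Finally, suppose $\bP$
is the direct limit of good posets $\bP_n$ $(n\in\N)$. Let $\dot U_n$ be the
$\bP_n$-name for the union of the basic open sets that some condition of the quotient
forces into $\dot U$. It names a dense open set, so comeagerly many $x$ are forced
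into every $\dot U_n$. For such an $x$, each $p\in\bP_n$ has an extension in $\bP$
forcing $x\in\dot U$.
\end{proof}

\begin{lem}\label{l:closed}
In a model $W$, let $\bP$ have the ccc and let $\R$ be $\sigma$-closed. Let
$G\times H$ be generic for $\bP\times\R$. Suppose that in $W[G]$ the set
$W\cap\N^\N$ is nonmeager and $\I$ is a $P$-ideal on $X$.
\begin{enumerate}[\upshape(a)]
\item In $W[G]$, let $\dot\F$ be an $\R$-name for a family of nonempty finite subsets
of $X$, and put
\[
 \F_r=\{F:\text{some $r'\le r$ forces $F\in\dot\F$}\}.
\]
If $\F_r$ is $\I$-large for every $r\le r_0$, then $r_0$ forces that $\dot\F$ is
$\I$-large.
\item Every subset of $X$ in $W[G][H]$ that is orthogonal to $\I$ is included in an
orthogonal set from $W[G]$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) It suffices to find one extension of $r_0$ forcing largeness. In $W[G]$ choose,
for each $r\le r_0$, a set $b_r\in\I$, infinitely many disjoint members of $\F_r$
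included in $b_r$, and extensions of $r$ witnessing their membership in $\F_r$. By the
ccc there is a countable $R\in W$, consisting of conditions below $r_0$, which
contains $r_0$ and is closed under taking these witnesses. Let $b\in\I$ almost include
$b_r$ for every $r\in R$.

In $W$, enumerate the extensions in $R$ of each $r\in R$ as $(r^{(n)}:n\in\N)$. Each
$x\in\N^\N$ determines a decreasing sequence by $r_{k+1}=r_k^{(x(k))}$. For finite
$E\subseteq b$, the set of $x$ such that some $r_k$ forces a specific subset of
$b\setminus E$ into $\dot\F$ is dense and open. Some $x\in W$ lies in all of these
sets. Its sequence belongs to $W$ and thus has a lower bound, which is as required.

(b) Apply (a) to the family of singletons of a name $\dot Z$ for the given set. It
follows that for some $r\in H$ the set
$\{x:\text{some $r'\le r$ forces $x\in\dot Z$}\}$ is orthogonal to $\I$.
\end{proof}

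\subsection{Notation}

Let $\kappa$ be inaccessible. Let $(\La,\prec)$ be a well-founded partial order in
which each set $m(\iota)=\{\nu:\nu\prec\iota\}$ has size less than $\kappa$. We call
its elements \emph{indices}, and its downward closed subsets \emph{initial}.

The letters $K$ and $L$ now denote nonempty finite sets of pairwise incomparable
indices. Put $m(K)=\bigcup_{\iota\in K}m(\iota)$ and $K\dn=K\cup m(K)$. We write
$L<K$ if $L\subseteq K\dn$ and $L\ne K$. In that case $K\setminus L$ is nonempty, and
every member of $L\setminus K$ lies strictly below a member of $K\setminus L$. Hence
the natural sum of the ordinals $\omega^{\operatorname{rank}(\iota)}$ is smaller over
$L$ than over $K$, and so $<$ is well founded.

If $|K|\ge2$, a \emph{$K$-selection} is a set $\{(\iota,x_\iota):\iota\in K\}$ with
each $x_\iota<\oone$. An \emph{$\{\iota\}$-selection} is a two element subset of
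$\{\iota\}\times\oone$. A set $C\subseteq\oone$ \emph{splits} a nonempty finite
$F\subseteq\La\times\oone$ if
\begin{equation}
 \min F<\gamma\le\max F\quad\text{for some $\gamma\in C$.}
\end{equation}

We shall add a surjection $e_\iota:\oone\to\{\iota\}\dn$ and a set
$S_\iota\subseteq\oone$ for each $\iota$, and a club $C_K$ for each $K$. The
corresponding formal symbols $\ce_\iota$, $\cS_\iota$ and $\cC_K$ are called
\emph{coordinates}. For $w\subseteq\La$, let $[w]$ be the set of all coordinates with
$\iota\in w$ or $K\subseteq w$. Put
\begin{equation}
 B(K)=\{\ce_\iota:\iota\in K\dn\}\cup\{\cS_\iota:\iota\in m(K)\}\cup\{\cC_L:L<K\}.
\end{equation}
A set $u$ of coordinates is \emph{stable} if
\begin{enumerate}[(a)]
\item $\ce_\iota\in u$ and $\nu\prec\iota$ imply $\ce_\nu\in u$,
\item $\cC_K\in u$ implies $B(K)\subseteq u$,
\item $\{\cS_\iota:\iota\in K\}\subseteq u$ implies $\cC_K\in u$.
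\end{enumerate}
The sets $B(K)$ are stable, as is $[w]$ for every initial $w$. Stability is preserved
by intersections and by unions of chains. By (c) and (b), a stable set containing
$\cS_\iota$ contains $\cS_\nu$ for all $\nu\prec\iota$.

\begin{lem}\label{l:chain}
Any two stable sets $u\subseteq v$ are joined by a continuous well-ordered chain of
stable sets which adds one coordinate at each step.
\end{lem}
\begin{proof}
Assuming $u\ne v$, it is enough to find one coordinate of $v\setminus u$ whose
addition to $u$ preserves stability. If $v\setminus u$ contains some $\ce_\iota$, add
one with $\iota$ minimal. Otherwise, if it contains some $\cC_K$ with
$B(K)\subseteq u$, add that.

In the remaining case $v\setminus u$ contains some $\cS_\iota$, since otherwise a
$\cC_K\in v\setminus u$ with $K$ minimal would have $B(K)\subseteq u$. Take $\iota$
minimal. To verify (c) for $u\cup\{\cS_\iota\}$, let $\iota\in K$ with $\cS_\nu\in u$
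for all other $\nu\in K$. Then $\cC_K\in v$, and $\cS_\nu\in u$ for all $\nu\in m(K)$.
If $\cC_K\notin u$, then a minimal $L\le K$ with $\cC_L\notin u$ has $\cC_L\in v$ and
$B(L)\subseteq u$, contrary to the case assumption.
\end{proof}

\subsection{The countably closed poset}

We define a poset $\bS_u$ for each stable $u$. The definition is made first for the
sets $B(K)$, by recursion on $K$, and then in general. A \emph{$K$-promise} is a nice
$\bS_{B(K)}$-name which every condition forces to be a club subset of $\oone$. A
condition $s\in\bS_u$ consists of
\begin{enumerate}[(a)]
\item a \emph{height} $\delta_s<\oone$ and a countable set
$\Om_s\subseteq\{\iota:\ce_\iota\in u\}$,
\item for each $\iota\in\Om_s$, a function
$e^s_\iota:\delta_s\to\Om_s\cap\{\iota\}\dn$,
\item for each $\cS_\iota\in u\cap[\Om_s]$, a set $S^s_\iota\subseteq\delta_s$,
\item for each $\cC_K\in u\cap[\Om_s]$, a closed set $C^s_K$ of ordinals with maximum
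$\delta_s$, and a countable set $\D^s_K$ of $K$-promises.
\end{enumerate}
The restriction $s\rs u'$ to a stable $u'\subseteq u$ keeps the height, the indices
$\iota\in\Om_s$ with $\ce_\iota\in u'$, and the data at coordinates in $u'$. For
$\Om\subseteq\Om_s$ and $\xi\le\delta_s$, let $\cl^s_\xi(\Om)$ be the closure of
$\Om$ under the maps $\iota\mapsto e^s_\iota(\eta)$ $(\eta<\xi)$. It is a subset of
$\Om_s$. We let $t\le s$ if
\begin{enumerate}[(a)]
\setcounter{enumi}{4}
\item $\delta_t\ge\delta_s$, $\Om_t\supseteq\Om_s$, and at all coordinates of $s$,
\[
 e^t_\iota\supseteq e^s_\iota,\quad S^t_\iota\cap\delta_s=S^s_\iota,\quad
 C^t_K\cap(\delta_s+1)=C^s_K,\quad \D^t_K\supseteq\D^s_K;
\]
\item $t\rs B(K)$ forces $C^t_K\setminus C^s_K\subseteq\dot D$ whenever
$\dot D\in\D^s_K$;
\item $C^t_K$ splits every $K$-selection $\sigma$ such that
\[
 x\in S^t_\iota\text{ for all }(\iota,x)\in\sigma,\qquad
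 \min\sigma\ge\delta_s,\qquad K\subseteq\cl^t_{\min\sigma}(\Om_s).
\]
\end{enumerate}
Clause (g) concerns only those $K$ with $\cS_\iota\in u$ for all $\iota\in K$, and
then $\cC_K\in u$.

Restriction preserves the order. Transitivity of (f) follows by induction. For (g),
let $r\le t\le s$, and let $\sigma$ be a selection relevant to $r\le s$. If
$\max\sigma<\delta_t$ use $t\le s$, and if $\min\sigma\ge\delta_t$ use $r\le t$. In
the remaining case $K\subseteq\Om_t$, and $\delta_t\in C^t_K$ splits $\sigma$.

The \emph{default values} at height $\delta$ are $e_\iota\equiv\iota$,
$S_\iota=\emptyset$, $C_K=\{\delta\}$ and $\D_K=\emptyset$. Using them, we can add any
$\iota$ with $\ce_\iota\in u$ to a condition without changing its height.

\begin{lem}\label{l:basic}
Every decreasing $\omega$-sequence in $\bS_u$ has a greatest lower bound, and these
bounds commute with restriction. The poset $\bS_u$ has the $\kappa$-cc, and it has
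size less than $\kappa$ if $u$ does.
\end{lem}
\begin{proof}
We may assume the lemma for $B(K)$ whenever $\cC_K\in u$. Given a decreasing sequence
$(s_n)$, let $\delta=\sup_n\delta_{s_n}$. Form $s$ by taking unions and adding
$\delta$ to each $C_K$. If the heights are not eventually constant, then $\delta$ is a
limit of ordinals forced into any given promise of any $s_n$. This gives (f) for
$s\le s_n$, and (g) holds because selections are finite. Any lower bound of the
sequence extends $s$, because its sets $C_K$ are closed, and each instance of (f) or
(g) involves only one promise or finitely many members of $\Om_s$.

The size estimate follows from the inaccessibility of $\kappa$. By the $\Delta$-system
lemma, among any $\kappa$ conditions there are two of the same height which agree at
their common coordinates, except possibly for the promises. Their union, completed by
default values, extends both.
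\end{proof}

\begin{lem}\label{l:proj}
For all stable $u\subseteq v$, restriction is a projection. That is, if $s\in\bS_v$
and $t\le s\rs u$, then there is an $r\le s$ with $r\rs u\le t$.
\end{lem}
\begin{proof}
Write $u\sqsubseteq v$ when this holds. The relation $\sqsubseteq$ is transitive. Note
that $\emptyset\sqsubseteq u$ says that every condition of $\bS_u$ has extensions of
arbitrarily large height.

\smallskip\noindent\emph{Chains.}
Let $(u_\alpha)$ be a continuous chain of stable sets with
$u_\alpha\sqsubseteq u_{\alpha+1}$ for all $\alpha$. We show by induction on $\beta$
that $u_\alpha\sqsubseteq u_\beta$ for $\alpha<\beta$. Only limits $\beta$ need
attention. Let $s\in\bS_{u_\beta}$ and $t\le s\rs u_\alpha$.

If $\beta$ has countable cofinality, take $\alpha=\beta_0<\beta_1<\cdots$ cofinal in
$\beta$. Starting with $r_0=t$, choose $r_n\le s\rs u_{\beta_n}$ such that
$r_{n+1}\rs u_{\beta_n}\le r_n$. Take the union, adding the supremum of the heights to
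each $C_K$. The result $r$ satisfies $r\rs u_{\beta_n}\le r_n$ for all $n$, by
Lemma~\ref{l:basic}. It extends $s$, because each instance of (e)--(g) occurs within
some $u_{\beta_n}$.

If $\beta$ has uncountable cofinality, all coordinates of $s$ lie in some $u_\gamma$
with $\alpha\le\gamma<\beta$. Find $r$ in $\bS_{u_\gamma}$ and complete it by default
values. The added sets $S_\iota$ are empty, so they create no instance of (g).

\smallskip\noindent\emph{Single steps.}
Let $v$ be stable with one more coordinate than the stable set $u$. We show that
$u\sqsubseteq v$, under the additional assumption
\begin{equation}\label{eq:step}
 \emptyset\sqsubseteq B(K)\sqsubseteq u
\end{equation}
if the new coordinate is $\cC_K$. Let $s\in\bS_v$ and $t\le s\rs u$. If the new
coordinate does not occur in $s$, complete $t$ by a default value where necessary. So
assume that it occurs.

If it is $\ce_\iota$, add $\iota$ to $\Om_t$, and extend $e^s_\iota$ to $\delta_t$
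using arbitrary values in $\Om_s\cap\{\iota\}\dn$. The closures in (g) gain only
$\iota$, and $\cS_\iota\notin v$. If it is $\cS_\iota$, adjoin $S^s_\iota$ to $t$
unchanged. As this set lies below $\delta_s$, no new instance of (g) arises.

Suppose it is $\cC_K$. By~\eqref{eq:step}, for every countable set $\D$ of
$K$-promises and every $\xi<\oone$,
\begin{equation}\label{eq:dense}
 \bigl\{t'\in\bS_u:\delta_{t'}>\xi\text{ and }
 t'\rs B(K)\Vdash\delta_{t'}\in\textstyle\bigcap\D\bigr\}\quad\text{is dense.}
\end{equation}
Indeed, take the greatest lower bound of a decreasing sequence $(t_n)$ of heights
above $\xi$, in which $t_{n+1}\rs B(K)$ forces a specific ordinal between
$\delta_{t_n}$ and $\delta_{t_{n+1}}$ into $\bigcap\D$. Choose $t'\le t$ in this set
for $\D=\D^s_K$, and adjoin $C^s_K\cup\{\delta_{t'}\}$ and $\D^s_K$ to it. This
satisfies (f), and there are no new instances of (g).

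\smallskip\noindent\emph{The induction.}
By Lemma~\ref{l:chain}, fix a well ordering of all coordinates whose initial segments
$v_\alpha$ are stable. We prove by induction on $\alpha$ that $u\sqsubseteq v$ for all
stable $u\subseteq v\subseteq v_\alpha$. By Lemma~\ref{l:chain} and the two preceding
parts, it is enough to prove~\eqref{eq:step} whenever $\cC_K\in v_\alpha$ and $u$ is
stable with $B(K)\subseteq u\subseteq v_\alpha$.

Let $\cC_K$ be the $\gamma$th coordinate. Then $\gamma<\alpha$ and
$B(K)\subseteq v_\gamma$, so the induction hypothesis gives
$\emptyset\sqsubseteq B(K)\sqsubseteq u\cap v_\gamma$. The chain
$(u\cap v_\beta:\gamma\le\beta\le\alpha)$ adds at most one coordinate at each step.
When it adds some $\cC_L$ to $u\cap v_\beta$, we have $\beta<\alpha$, and therefore
$\emptyset\sqsubseteq B(L)\sqsubseteq u\cap v_\beta$ by the induction hypothesis. The
two preceding parts now give $u\cap v_\gamma\sqsubseteq u$, which
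proves~\eqref{eq:step}.
\end{proof}

Put $\bS=\bS_{[\La]}$. A generic filter for $\bS$ restricts to a generic filter $g_u$
for each $\bS_u$. For $u\subseteq v$, the model $V[g_v]$ is an extension of $V[g_u]$
by
\begin{equation}
 \bS_v/g_u=\{s\in\bS_v:s\rs u\in g_u\}.
\end{equation}
This quotient is $\sigma$-closed. Indeed, a decreasing sequence $(s_n)$ in it belongs
to $V$. By genericity $g_u$ contains a lower bound of the $s_n\rs u$, and hence it
contains the restriction of the greatest lower bound of the $s_n$.

We write $e_\iota$, $S_\iota$, $C_K$ and $\cl_\xi$ for the generic objects. Each
$e_\iota$ maps $\oone$ onto $\{\iota\}\dn$. To obtain a value $\nu$, add $\iota$ and
$\nu$ to a given condition, use the value $\nu$ in the single step from
$\{\ce_{\nu'}:\nu'\prec\iota\}$ to $\{\ce_{\nu'}:\nu'\preceq\iota\}$, and apply
Lemma~\ref{l:proj}.

\subsection{The chain condition}

Suppose now that each index $\iota$ carries a name $\vec a^\iota$ for a hitting tower
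in the extension by $\bT_{m(\iota)}$, where the posets $\bT_w$ are defined recursively
as follows.

For initial $w$, work in $V[g_{[w]}]$. Let $\bP_w$ consist of the finite partial
functions $p$ on $w$ such that each $p(\iota)$ is a pair of finite sets
$F^p_\iota\subseteq S_\iota$ and $P^p_\iota\subseteq\oone$. Let $q\le p$ if
$\dom(q)\supseteq\dom(p)$ and, for every $\iota\in\dom(p)$,
\begin{equation}
 q\rs m(\iota)\Vdash_{\bP_{m(\iota)}}q(\iota)\le p(\iota)
 \text{ in }\Q_\iota=\Q(\vec a^\iota,S_\iota).
\end{equation}
Let $\bT_w$ be the dense part of $\bS_{[w]}*\dot\bP_w$ consisting of the pairs $(s,p)$
with $\dom(p)\subseteq\Om_s$ and $F^p_\iota\subseteq S^s_\iota$ for all
$\iota\in\dom(p)$. It has size less than $\kappa$ if $w$ does.

If $w\subseteq w'$ are initial, $p\in\bP_{w'}$ and $q\le p\rs w$, then
$q\cup p\rs(w'\setminus w)$ extends both $p$ and $q$. Thus $\bP_w$ is a complete
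suborder of $\bP_{w'}$, and by Lemma~\ref{l:proj}, $\bT_w$ is a complete suborder of
$\bT_{w'}$. If $K\cap w=\emptyset$ and $m(K)\subseteq w$, then $\bP_{w\cup K}$ is
forcing equivalent to $\bP_w*\prod_{\iota\in K}\Q_\iota$. In particular, along any
well ordering of $w$ extending $\prec$, the poset $\bP_w$ is a finite support
iteration of the $\Q_\iota$. So Lemma~\ref{l:category} applies to $\bP_w$ in any model
where it has the ccc.

The tower $\vec a^\iota$ is assumed to be hitting only in the model generated by the
predecessors of $\iota$. The next lemma shows that this is enough.

\begin{lem}\label{l:main}
The poset $\bS$ forces that $\bP_\La$ has the ccc and that every $S_\iota$ is
unbounded.
\end{lem}
\begin{proof}
For initial $w$, the poset $\bP_w$ has the ccc as soon as $\bP_{K\dn}$ has it for
every $K\subseteq w$. To see this, take uncountably many conditions whose domains form
a $\Delta$-system. We may assume that the root is nonempty, and we let $K$ be its set
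of maximal elements. Two of the conditions have compatible restrictions to $K\dn$, and
their domains are disjoint outside $K\dn$, so they are compatible.

We prove by induction on $K$ that $\bS$ forces $\bP_{K\dn}$ to have the ccc. Since
$\sigma$-closed forcing preserves the ccc and preserves uncountable antichains, the
ccc of $\bP_w$ may be checked in any $V[g_u]$ with $[w]\subseteq u$. By the induction
hypothesis and the first paragraph,
\begin{equation}\label{eq:IH}
 \bP_{m(K)\cup K'}\text{ has the ccc for every }K'\subsetneq K,
\end{equation}
including $K'=\emptyset$. Put
\[
 g=g_{B(K)},\qquad W=V[g],\qquad \R=\bS_{[K\dn]}/g,
\]
and let $G$ be generic for $\bP_{m(K)}$ over $W$. The ideal $\I_K$ belongs to $W[G]$.
The poset $\R$ adds $C_K$ and $Y=\{(\iota,x):\iota\in K,\ x\in S_\iota\}$. By
Lemma~\ref{l:ccc} and the product lemma, it suffices to show that over $W[G]$, the
poset $\R$ forces every unbounded family of nonempty finite subsets of $Y$ to be
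$\I_K$-large. We consider only the dense set of $r\in\R$ with $K\subseteq\Om_r$.

Working in $W$, call a nonempty finite $F\subseteq K\times\oone$ a \emph{cluster} if
\begin{enumerate}[(i)]
\item $F$ includes no $K$-selection, and
\item for each $L<K$, the club $C_L$ splits every $L$-selection
\[
 \sigma\subseteq F\cup\{(\nu,x):\nu\in m(K),\ x\in S_\nu\}
\]
such that $\sigma\cap F\ne\emptyset$ and $L\subseteq\cl_{\min\sigma}(K)$.
\end{enumerate}
When $|K|=1$, the clusters are exactly the singletons.

\begin{claim}\label{c:cluster}
Let $r\in\R$.
\begin{enumerate}[\upshape(a)]
\item $r$ forces that every nonempty finite $F\subseteq Y$ with $\min F\ge\delta_r$
which is not split by $C_K$ is a cluster.
\item For every cluster $F$ with $\min F$ large enough, some extension of $r$ in $\R$
forces $F\subseteq Y$.
\end{enumerate}
\end{claim}
\begin{proof}
(a) Clause (g) of the ordering gives (i), and it gives (ii) when
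$\min\sigma\ge\delta_r$. If $\min\sigma<\delta_r$, then $L\subseteq\Om_r$, and
$\delta_r\in C_L$ splits $\sigma$.

(b) The functions $e_\iota$ $(\iota\in K)$ together enumerate $K\dn$. So there is a
$t_0\le r\rs B(K)$ in $g$ with $\Om_r\subseteq\cl_{\delta_{t_0}}(K)$. Let $F$ be a
cluster with $\min F\ge\delta_{t_0}$. By~\eqref{eq:dense}, choose $t\le t_0$ in $g$
which has $\delta_t>\max F$ and forces $\delta_t\in\bigcap\D^r_K$. Define $r'\in\R$ by
$r'\rs B(K)=t$ and
\[
 C^{r'}_K=C^r_K\cup\{\delta_t\},\quad \D^{r'}_K=\D^r_K,\quad
 S^{r'}_\iota=S^r_\iota\cup\{x:(\iota,x)\in F\}\quad(\iota\in K).
\]
To see that $r'\le r$, only (g) needs checking. Let $\sigma$ be an $L$-selection as in
(g), and put $\xi=\min\sigma\ge\delta_r$. If $L\cap K=\emptyset$, use
$t\le r\rs B(K)$. Otherwise $\sigma$ meets $F$, and $L\ne K$ by (i). If
$\xi<\delta_{t_0}$, then $L\subseteq\Om_{t_0}$, and $\delta_{t_0}\in C_L$ splits
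$\sigma$. If $\xi\ge\delta_{t_0}$, then $\cl_\xi(\Om_r)=\cl_\xi(K)$, and (ii) applies.
\end{proof}

Part (b), with $K=\{\iota\}$, shows that $S_\iota$ is unbounded.

\begin{claim}\label{c:large}
In $W[G]$, every unbounded family $\mathcal E$ of clusters is $\I_K$-large.
\end{claim}
\begin{proof}
Suppose $K=\{\iota\}$. The tower $\vec a^\iota$ is hitting in
$V[g_{[m(\iota)]}][G]$, and $W$ is a $\sigma$-closed extension of
$V[g_{[m(\iota)]}]$. By Lemmas~\ref{l:category} and~\ref{l:closed}(b), the tower is
still hitting in $W[G]$, as needed.

Suppose $|K|\ge2$. By (i), we may assume that all members of $\mathcal E$ are included
in $K'\times\oone$ for a single $K'\subsetneq K$. Let $H$ be generic for $\R$ over
$W[G]$. By Claim~\ref{c:cluster}(b), the family $\{F\in\mathcal E:F\subseteq Y\}$ is
unbounded. By~\eqref{eq:IH}, the product $\prod_{\iota\in K'}\Q_\iota$ has the ccc in
$W[H][G]=W[G][H]$. By Lemma~\ref{l:ccc}, some $a^K_\xi$ therefore includes infinitely
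many disjoint members of $\mathcal E$. This statement is absolute to $W[G]$.
\end{proof}

Now work in $W[G]$, and let $\dot\F$ be an $\R$-name for an unbounded family of
nonempty finite subsets of $Y$. By Lemmas~\ref{l:category} and~\ref{l:closed}(a), it
remains to show that $\F_r$ is $\I_K$-large for each $r\in\R$. Put $\F^0=\F_r$. Let
$\F^{n+1}$ consist of the finite, possibly empty, sets $F\subseteq K\times\oone$ for
which
\begin{equation}\label{eq:deriv}
 \{F':F'\text{ is a cluster and }F\cup F'\in\F^n\}\quad\text{is unbounded.}
\end{equation}
By closing under bounds for those families in~\eqref{eq:deriv} that are bounded, we
obtain a club $D$ with the following property. If $\gamma\in D$,
$F\subseteq K\times\gamma$, and $F\cup F'\in\F^n$ for some cluster $F'$ with
$\min F'\ge\gamma$, then $F\in\F^{n+1}$. Since $\bP_{m(K)}$ has the ccc, we may take
$D\in W$.

Extend $r$ by adding a name for $D$ to $\D^r_K$. This does not change $r\rs B(K)$, and
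it forces $C_K\setminus(\delta_r+1)\subseteq D$. In a generic extension below this
condition, pick a member $F$ of $\dot\F$ lying above $\delta_r$ and $\min D$. Then
$F\in\F^0$. The points of $C_K$ cut $F$ into consecutive pieces $F_1,\dots,F_k$, which
are clusters by Claim~\ref{c:cluster}(a). For each $i$ there is a $\gamma\in D$ with
$F_1\cup\dots\cup F_{i-1}\subseteq K\times\gamma$ and $\gamma\le\min F_i$. Removing the
pieces from the top one at a time, we conclude that $\emptyset\in\F^k$, where $k\ge1$.

Back in $W[G]$, we prove the following by induction on $n$. For every $F\in\F^n$ there
is a $b\in\I_K$ such that, for each finite $E$, some $F'\subseteq b\setminus E$
satisfies $F\cup F'\in\F^0$, with $F'\ne\emptyset$ if $n\ge1$. The case $n=0$ is
trivial. Let $F\in\F^{n+1}$. By Claim~\ref{c:large} there are disjoint clusters $F'_i$
$(i\in\N)$, with union in $\I_K$, such that $F\cup F'_i\in\F^n$. Let $b_i$ witness the
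induction hypothesis for $F\cup F'_i$, and let $b\in\I_K$ almost include
$\bigcup_iF'_i$ and every $b_i$. Given $E$, choose $i$ with
$F'_i\subseteq b\setminus E$. Then choose
$F''\subseteq b_i\setminus\bigl(E\cup(b_i\setminus b)\bigr)$ with
$F\cup F'_i\cup F''\in\F^0$. The set $F'=F'_i\cup F''$ is as required.

Applying this to $\emptyset\in\F^k$ shows that $\F_r$ is $\I_K$-large.
\end{proof}

\subsection{Proof of Theorem}

Let $\La$ be the least set containing every triple $\iota=(w,\vec a,\zeta)$ such that
\begin{enumerate}[(a)]
\item $w$ is an initial set of previously constructed indices, with $|w|<\kappa$,
\item $\vec a$ is a nice $\bT_w$-name which every condition forces to be a hitting
tower,
\item $\zeta<\lambda$,
\end{enumerate}
where we declare $m(\iota)=w$ and $\vec a^\iota=\vec a$. This recursion makes sense
because $\bT_w$ depends only on the indices in $w$. It closes off in $\kappa$ steps,
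and $|\La|=\lambda^{<\kappa}=\lambda$. We force with $\bT=\bT_\La$.

By Lemmas~\ref{l:basic} and~\ref{l:main}, the poset $\bT$ preserves $\oone$ and has
the $\kappa$-cc. The functions $e_\iota$ collapse every cardinal strictly between
$\oone$ and $\kappa$. Thus $\kappa$ becomes $\aleph_2$, and the reals of $V$ form a set
of size $\aleph_1$, which is nonmeager by Lemma~\ref{l:category}.

Since $|\bT|=\lambda=\lambda^{<\kappa}$, the continuum is at most $\lambda$. For the
reverse inequality, consider the hitting tower with $a_{x+1}=x$, and $a_\xi=\xi$ for
nonsuccessor $\xi$. A condition of $\Q(\vec a,S)$ can keep any unused point $x$ out of
the generic set, by putting $x+1$ into $P$. There are $\lambda$ minimal indices $\iota$
carrying this tower, and each gives the real
\[
 \{n:\text{the $n$th element of $S_\iota$ is in the generic set of $\Q_\iota$}\}.
\]
These reals are distinct by genericity. Hence $2^{\aleph_0}=\lambda$.

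It remains to verify $\pid$. Let $G$ be generic for $\bT$. In $V[G]$, let $\I$ be a
$P$-ideal on an ordinal $X$ which is not a countable union of orthogonal sets. In $V$,
put $\theta=2^{\lambda+|X|}$, and take an elementary embedding $j:V\to M$ with critical
point $\kappa$ such that $j(\kappa)>\theta$ and $M^\theta\subseteq M$. Then $M[G]$
contains $\I$ and all subsets of $\N\times X$ from $V[G]$. So the assumptions on $\I$
also hold in $M[G]$. Below, posets indexed by subsets of $j(\La)$ are computed in $M$.

The set $w=j[\La]$ belongs to $M$. It is initial in $j(\La)$, because
$m(j(\iota))=j[m(\iota)]$. Every condition of $\bT_w$ lies in $\bT_{j(w')}$ for some
initial $w'\subseteq\La$ of size less than $\kappa$, and
$\bT_{j(w')}=j(\bT_{w'})=j[\bT_{w'}]$. Thus $j$ maps $\bT$ isomorphically onto the
complete suborder $\bT_w$ of $j(\bT)$, and this isomorphism belongs to $M$. Take a
generic filter $G^*\supseteq j[G]$ for $j(\bT)$, and lift $j$ to an elementary
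embedding
\begin{equation}
 j:V[G]\to M[G^*].
\end{equation}
By elementarity, $\oone$ is preserved in $M[G^*]$.

Call the tower $a_\xi=\xi$ \emph{trivial}. It is hitting, and any two conditions of
its poset are compatible. In $M$, enlarge $w$ by $\theta$ many minimal indices carrying
the trivial tower, and then by one more index above all of these and above $w$, again
carrying the trivial tower. Let $w_1$ be the resulting initial set, which has size
$\theta<j(\kappa)$. The poset $\bP_{w_1}$ is forcing equivalent to $\bP_w$. Therefore
\begin{equation}
 M[G^*\cap\bT_{w_1}]=M[G][H],
\end{equation}
where $H$ is generic over $M[G]$ for the poset $\bS_{[w_1]}/g_{[w]}$, which is
$\sigma$-closed in $M[g_{[w]}]$. By Easton's lemma, $H$ adds no countable sequences to
$M[G]$. It collapses $\theta$ to $\aleph_1$.

Work in $M[G][H]$. Enumerate the orthogonal sets of $M[G]$ as $(Z_\xi:\xi<\oone)$, and
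choose a $\subseteq^*$-increasing cofinal sequence $(b_\xi:\xi<\oone)$ in $\I$. Since
countably many of the $Z_\xi$ never cover $X$, there is an injection $y:\oone\to X$
with $y(\xi)\notin\bigcup_{\eta<\xi}Z_\eta$. Define a tower by
\begin{equation}
 a_\xi=\xi\cap y^{-1}[b_\xi].
\end{equation}
If $Z\subseteq\oone$ is orthogonal to this tower, then $y[Z]$ is orthogonal to $\I$. By
Lemmas~\ref{l:category} and~\ref{l:closed}(b), $y[Z]\subseteq Z_\eta$ for some $\eta$,
and so $Z$ is countable. Thus the tower is hitting.

Consequently some index $\iota\in j(\La)$ with $m(\iota)=w_1$ carries a name for this
tower. By Lemma~\ref{l:main} and~\eqref{eq:A}, $M[G^*]$ contains an unbounded
$A\subseteq\oone$ with $A\cap\xi\subseteq^*a_\xi$ for all $\xi$. Since $j\rs X\in M$,
the uncountable set $j[y[A]]$ belongs to $M[G^*]$. Each of its countable subsets there
is almost included in some $j[b_\xi]$. As $b_\xi$ is a countable member of $V[G]$, we
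have $j[b_\xi]=j(b_\xi)\in j(\I)$. Hence $j(\I)$ satisfies alternative (i) of the
dichotomy in $M[G^*]$, and by elementarity $\I$ satisfies it in $V[G]$. \qed

\begin{thebibliography}{ARS85}

\bibitem[ARS85]{ARS}
Uri Abraham, Matatyahu Rubin, and Saharon Shelah, \emph{On the consistency of some
partition theorems for continuous colorings, and the structure of $\aleph_1$-dense
real order types}, Ann. Pure Appl. Logic \textbf{29} (1985), 123--206.

\bibitem[AS81]{AS}
Uri Abraham and Saharon Shelah, \emph{Martin's axiom does not imply that every two
$\aleph_1$-dense sets of reals are isomorphic}, Israel J. Math. \textbf{38} (1981),
161--176.

\bibitem[AT97]{AT}
Uri Abraham and Stevo Todor\v cevi\'c, \emph{Partition properties of $\omega_1$
compatible with CH}, Fund. Math. \textbf{152} (1997), 165--181.

\bibitem[AM15]{AM}
David Asper\'o and Miguel Angel Mota, \emph{Forcing consequences of PFA together with
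the continuum large}, Trans. Amer. Math. Soc. \textbf{367} (2015), 6103--6129.

\bibitem[Bau76]{B}
James E. Baumgartner, \emph{Almost-disjoint sets, the dense set problem and the
partition calculus}, Ann. Math. Logic \textbf{9} (1976), 401--439.

\bibitem[DJ74]{DJ}
Keith J. Devlin and H\aa vard Johnsbr\aa ten, \emph{The Souslin problem}, Lecture Notes
in Math., vol.~405, Springer, 1974.

\bibitem[Hau36]{Ha}
Felix Hausdorff, \emph{Summen von $\aleph_1$ Mengen}, Fund. Math. \textbf{26} (1936),
241--255.

\bibitem[Hir07]{H07}
James Hirschorn, \emph{Random trees under CH}, Israel J. Math. \textbf{157} (2007),
123--153.

\bibitem[Hir08]{H08}
James Hirschorn, \emph{On the strength of Hausdorff's gap condition}, arXiv:0806.4732,
2008.

\bibitem[JS90]{JS}
Haim Judah and Saharon Shelah, \emph{The Kunen--Miller chart (Lebesgue measure, the
Baire property, Laver reals and preservation theorems for forcing)}, J. Symbolic Logic
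\textbf{55} (1990), 909--927.

\bibitem[She84]{Sh84}
Saharon Shelah, \emph{Can you take Solovay's inaccessible away?}, Israel J. Math.
\textbf{48} (1984), 1--47.

\bibitem[She00]{Sh00}
Saharon Shelah, \emph{Covering of the null ideal may have countable cofinality}, Fund.
Math. \textbf{166} (2000), 109--136.

\bibitem[Tod00]{T00}
Stevo Todor\v cevi\'c, \emph{A dichotomy for P-ideals of countable sets}, Fund. Math.
\textbf{166} (2000), 251--267.

\bibitem[Tod11]{T11}
Stevo Todor\v cevi\'c, \emph{Combinatorial dichotomies in set theory}, Bull. Symbolic
Logic \textbf{17} (2011), 1--72.

\bibitem[Via08]{V}
Matteo Viale, \emph{A family of covering properties}, Math. Res. Lett. \textbf{15}
(2008), 221--238.

\end{thebibliography}

\end{document}
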